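\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,amsfonts}

\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dy}{\,{\rm d}y}
\newcommand{\dz}{\,{\rm d}z}
\newcommand{\dr}{\,{\rm d}r}
\newcommand{\dt}{\,{\rm d}t}
\newcommand{\Div}{{\rm div}\,}
\newcommand{\dist}{{\rm dist}}
\newcommand{\osc}{{\rm osc}_\ell\,}
\newcommand{\vr}{\varrho}
\newcommand{\vu}{{\bf u}}
\newcommand{\vU}{{\bf U}}
\newcommand{\vV}{{\bf V}}
\newcommand{\vK}{{\bf K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{df}{Definition}
\newtheorem{rmk}{Remark}

\begin{document}

\title{Continuity equation beyond the DiPerna--Lions exponents:\\
the sharp range for renormalization\\ and for the continuity of vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the exponents for which all distributional solutions $\vr\in L^\infty_tL^\beta_x$ of the continuity equation with velocity in $L^1_tW^{1,q}_x$ are renormalized. In dimension $d\ge2$ this happens if and only if $\frac1q+\frac{d-1}{d\beta}\le1$ and $(q,\beta)\ne(d,1)$. Nothing is assumed about the sign of the solution or about the divergence of the velocity. The same condition is necessary and sufficient for the measure of the vacuum set to be always continuous in time. For bounded divergence it gives uniqueness of sign-changing solutions, which closes the gap between the DiPerna--Lions theorem and the known counterexamples, up to the single pair $(d,1)$. As applications, every weak solution of the three-dimensional compressible Navier--Stokes equations with $\gamma\ge4/3$ is renormalized, and so is every weak solution of the two-dimensional Euler equations with vorticity in $L^{3/2}$.
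\end{abstract}

\section{Introduction}

The subject of this paper is the continuity equation
\begin{equation}\label{co}
\partial_t\vr+\Div(\vr\vu)=0\quad\mbox{in }Q=I\times\Omega,\qquad I=(0,T),\quad\Omega\subset\R^d,\quad d\ge2,
\end{equation}
for a density and a velocity in the classes
\begin{equation}\label{class}
\vr\in L^\alpha(I;L^\beta_{\rm loc}(\Omega)),\qquad \vu\in L^p(I;W^{1,q}_{\rm loc}(\Omega;\R^d)),\qquad\frac1\alpha+\frac1p\le1 .
\end{equation}
Most qualitative information about $\vr$ comes from the renormalization property, that is, from the chain rule for nonlinear functions $b(\vr)$. This is how DiPerna and Lions \cite{DL} prove uniqueness. It is also how Novotn\'y and Pokorn\'y \cite{NP} prove that the vacuum set $\{x\,|\,\vr(t,x)=0\}$ of a compressible flow evolves continuously. By \cite{DL}, the property holds automatically when
\begin{equation}\label{DLrange}
\frac1q+\frac1\beta\le1,
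\end{equation}
which is the condition that makes $|\vr|\,|\nabla\vu|$ integrable.

We show that the quantity which matters is $|\vr|^{(d-1)/d}|\nabla\vu|$. Every distributional solution is renormalized as soon as
\begin{equation}\label{A}
\frac1q+\frac{d-1}{d}\,\frac1\beta\le1,\qquad(q,\beta)\ne(d,1),
\end{equation}
whatever its sign and whatever the divergence of $\vu$. This is Theorem \ref{T1}. For all other pairs $(q,\beta)$ the statement is false, see Theorem \ref{T4}.

These results answer the following questions.
\begin{enumerate}
\item How much spatial integrability is needed to pass from distributional to renormalized solutions? The question is raised in the introduction of \cite{NP}, where (\ref{DLrange}) is used. For the compressible Navier--Stokes equations, Feireisl \cite{Fe} points out that it is not known whether every weak solution is renormalized. Corollary \ref{C1} shows that it is, in a range containing the whole range $\gamma>d/2$ of the Lions--Feireisl theory \cite{Li}, \cite{FNP}.
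\item Can the measure of the vacuum set of a distributional solution be discontinuous in time? Theorems \ref{T2} and \ref{T4} show that this is possible exactly when (\ref{A}) fails.
\item If the divergence is bounded, are solutions of arbitrary sign unique beyond (\ref{DLrange})? Theorem \ref{T3} shows that they are, under (\ref{A}).
\end{enumerate}

The third question has received much attention. For solenoidal fields, Modena and Sz\'ekelyhidi \cite{MSz} and then Modena and Sattig \cite{MS} obtained non-uniqueness by convex integration, the latter for $\frac1q+\frac1\beta>1+\frac1d$. Cheskidov and Luo \cite{CL} reached $\frac1q+\frac1\beta>1$ for $d\ge3$, but with $\alpha=p=1$, which violates the last condition in (\ref{class}). In the positive direction, Caravenna and Crippa \cite{CC} treated integrable solutions for $q>d$ under additional hypotheses on the field, including forward uniqueness of its trajectories.

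The two works closest to ours are the following. Bru\`e, Colombo and De Lellis \cite{BCDL} proved uniqueness among \emph{nonnegative} solutions, for bounded divergence and strict inequality in (\ref{A}). Bru\`e, Colombo and Kumar \cite{BCK} proved that, whenever $\frac1q+\frac{d-1}{d\beta}>1$, uniqueness in $L^\infty(I;L^\beta)$ fails for some solenoidal field in $L^\infty(I;W^{1,q})$. The exponent in (\ref{A}) is thus due to these authors. The proof in \cite{BCDL} represents the solution as a superposition of trajectories (cf. Ambrosio \cite{Am}), and for this the sign is essential. To our knowledge, uniqueness of sign-changing solutions between (\ref{DLrange}) and (\ref{A}) has remained open, as has renormalization for fields with unbounded divergence.

Our proof does not represent the solution by trajectories. As in \cite{DL}, we average $\vr$ at a small scale, but we let the averaging kernel be transported by an approximation of $\vu$. The approximation is so close to $\vu$ in $L^{\beta'}$ that the commutator is small, and consequently it has no useful Lipschitz bound. The main observation is that its flow nevertheless keeps most of a family of concentric spheres well separated. A kernel which varies only across these spheres stays uniformly Lipschitz. After a while the kernel has to be renewed, and both the commutator and the frequency of renewals are governed by $|\vr|^{(d-1)/d}|\nabla\vu|$. Lipschitz test functions built from a flow were used, in a different way, in \cite{CC}. We also borrow the two-point Gronwall argument of Crippa and De Lellis \cite{CDL}, and the splitting of a potential at a variable radius, which goes back to Hedberg \cite{He}.

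Section \ref{S2} fixes the notions of solution and Section \ref{S3} states the results. Standard tools are gathered in Section \ref{S4}. Theorem \ref{T1} is proved in Section \ref{S5}, its consequences in Section \ref{S6}, and its optimality in Section \ref{S7}.

We close with the notation. All Lebesgue exponents lie in $[1,\infty]$, and a prime denotes the conjugate exponent. The ball with center $x$ and radius $r$ is $B_r(x)$, and $B_r=B_r(0)$. We write $|E|$ for the Lebesgue measure of $E$ and $1_E$ for its characteristic function. The space $C_{\rm weak}(\overline I;L^\beta(\Omega))$ consists of the bounded maps $g:\overline I\to L^\beta(\Omega)$ such that $t\mapsto\int_\Omega g(t)\xi\dx$ is continuous for each $\xi\in L^{\beta'}(\Omega)$. The letters $C$, $c$ stand for positive constants which may differ from line to line.

\section{Notions of solutions to the continuity equation}\label{S2}

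It is convenient to allow a source term and to consider
\begin{equation}\label{cof}
\partial_t\vr+\Div(\vr\vu)=f\quad\mbox{in }Q .
\end{equation}
The renormalizing functions are
\begin{equation}\label{ren}
b\in C^1(\R),\qquad b'\in C_c(\R).
\end{equation}
We follow the terminology of \cite{NP}, except that solutions may change sign.

\begin{df}\label{D1}
Let $\vu\in L^1(I;W^{1,1}_{\rm loc}(\Omega;\R^d))$ and $f,\vr,|\vr\vu|\in L^1(I;L^1_{\rm loc}(\Omega))$.
\begin{enumerate}
\item The function $\vr$ is a \emph{distributional solution} if (\ref{cof}) holds in ${\cal D}'(Q)$. It has the \emph{initial datum} $\vr_0\in L^1_{\rm loc}(\Omega)$ if, for all $\varphi\in C_c^\infty([0,T)\times\Omega)$,
$$
\int_Q(\vr\partial_t\varphi+\vr\vu\cdot\nabla\varphi+f\varphi)\dx\dt+\int_\Omega\vr_0\varphi(0,\cdot)\dx=0 .
$$
\item A distributional solution is \emph{renormalized} if, for all $b$ in (\ref{ren}),
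\begin{equation}\label{rco}
\partial_tb(\vr)+\Div(b(\vr)\vu)+\big(\vr b'(\vr)-b(\vr)\big)\Div\vu=b'(\vr)f\quad\mbox{in }{\cal D}'(Q).
\end{equation}
\item Let $f=0$. A distributional solution $\vr\in C_{\rm weak}(\overline I;L^1(\Omega))$ is a \emph{renormalized time integrated distributional solution} if
\begin{equation}\label{rint}
\Big[\int_\Omega b(\vr)\varphi\dx\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int_\Omega\Big(b(\vr)(\partial_t\varphi+\vu\cdot\nabla\varphi)-\big(\vr b'(\vr)-b(\vr)\big)\varphi\,\Div\vu\Big)\dx\dt
\end{equation}
for all $b$ in (\ref{ren}), all $t_1,t_2\in\overline I$ and all $\varphi\in C_c^\infty(\overline I\times\Omega)$.
\end{enumerate}
The word \emph{distributional} is replaced by \emph{weak} if the test functions are not required to vanish near $\partial\Omega$.
\end{df}

The pure transport equation $\partial_ts+\vu\cdot\nabla s=0$ is understood as (\ref{cof}) with $\vr=s$ and $f=s\,\Div\vu$. This product is then assumed to be locally integrable.

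\section{Main results}\label{S3}

\subsection{Passage from distributional to renormalized solutions}

\begin{thm}\label{T1}
Let $\Omega\subset\R^d$, $d\ge2$, be open and let $q,\beta$ satisfy (\ref{A}). Let $\vr,\vu$ belong to the class (\ref{class}) and let $f\in L^1(I;L^1_{\rm loc}(\Omega))$. If $\vr$ is a distributional solution of (\ref{cof}), then it is renormalized.
\end{thm}

\begin{rmk}\label{R1}
\begin{enumerate}
\item Condition (\ref{A}) means
$$
\beta'\le\frac{(d-1)q}{d-q}\ \mbox{ if }q<d,\qquad\beta>1\ \mbox{ if }q=d,\qquad\beta\ge1\ \mbox{ if }q>d .
$$
In each case $W^{1,q}_{\rm loc}\subset L^{\beta'}_{\rm loc}$, so that $|\vr\vu|\in L^1(I;L^1_{\rm loc}(\Omega))$.
\item The choice $f=s\,\Div\vu$ gives the same result for the pure transport equation.
\end{enumerate}
\end{rmk}

\subsection{Vacuum and uniqueness}

For nonnegative renormalized solutions, the continuity statements of the next theorem are due to Novotn\'y and Pokorn\'y \cite{NP}. Here renormalization is no longer a hypothesis.

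\begin{thm}\label{T2}
Let $\Omega$ be bounded and open, let $q,\beta$ satisfy (\ref{A}), and let $\vu\in L^1(I;W^{1,q}(\Omega;\R^d))$. Let $\vr\in C_{\rm weak}(\overline I;L^\beta(\Omega))$ be a distributional solution of (\ref{co}). Then:
\begin{enumerate}
\item $\vr$ is a renormalized time integrated distributional solution, and $\vr\in C(\overline I;L^1(\Omega))$.
\item The function $s_\vr=1_{\{\vr=0\}}$ belongs to $C(\overline I;L^1(\Omega))$ and solves the pure transport equation. In particular, $t\mapsto|\{x\in\Omega\,|\,\vr(t,x)=0\}|$ is continuous on $\overline I$.
\end{enumerate}
\end{thm}

\begin{thm}\label{T3}
Let $\Omega$ be a bounded Lipschitz domain, let $q,\beta$ satisfy (\ref{A}), and let $\frac1\alpha+\frac1p\le1$. Let $\vu\in L^p(I;W^{1,q}(\Omega;\R^d))$ have zero trace on $\partial\Omega$. Let $\vr_1,\vr_2\in L^\alpha(I;L^\beta_{\rm loc}(\Omega))$ be distributional solutions of (\ref{co}), of arbitrary sign, with the same initial datum.
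\begin{enumerate}
\item If $(\Div\vu)^+\in L^1(I;L^\infty(\Omega))$, then $\vr_1=\vr_2$ a.e. in $Q$.
\item Without any assumption on $\Div\vu$, let $0\le R\in L^{p'}(I;L^{q'}(\Omega))$ be any distributional solution of (\ref{co}). Then $\vr_1=\vr_2$ a.e. outside the vacuum set $\{R=0\}$.
\end{enumerate}
Statement 1 holds also on the flat torus. It holds on $\Omega=\R^d$ for $\vu\in L^p(I;W^{1,q}_{\rm loc}(\R^d;\R^d))$ such that $|\vu|/(1+|x|)\in L^1(I;L^1(\R^d))+L^1(I;L^\infty(\R^d))$.
\end{thm}

\begin{rmk}\label{R2}
\begin{enumerate}
\item By \cite{BCK}, Statement 1 fails for solenoidal fields when $\frac1q+\frac{d-1}{d\beta}>1$. The uniqueness problem in $L^\infty(I;L^\beta)$ for solenoidal fields in $L^1(I;W^{1,q})$ is therefore decided for every pair $(q,\beta)\ne(d,1)$.
\item Outside the range (\ref{DLrange}), the bound on the divergence in Statement 1 cannot be omitted. Choose $1-\frac dq<a<1-d+\frac d\beta$ and set, near the origin and for small times,
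$$
\vu=|x|^{a-1}x,\qquad\vr=x_1|x|^{-d-a}\,1_{\{|x|^{1-a}<(1-a)t\}} .
$$
Since $\Div(x_1x|x|^{-d-1})=0$ in ${\cal D}'(\R^d)$, this is a nontrivial solution with zero datum. The example also shows that $b(\vr)=|\vr|$ is in general not admissible in Theorem \ref{T1}.
\end{enumerate}
\end{rmk}

\subsection{Optimality of the exponents}

\begin{thm}\label{T4}
Let $\Omega=(0,1)^d$ and suppose that $q,\beta$ do not satisfy (\ref{A}). Then there exist $\vu\in L^\infty(I;W^{1,q}_0(\Omega;\R^d))$ and a distributional solution $0\le\vr\in C_{\rm weak}(\overline I;L^\beta(\Omega))$ of (\ref{co}), with $|\vr\vu|\in L^1(Q)$, such that
$$
\vr(t,\cdot)=1\ \mbox{ for }t\le T/2,\qquad\limsup_{t\to T/2+}|\{x\in\Omega\,|\,\vr(t,x)=0\}|\ge1-2^{-d}.
$$
This solution is not renormalized.
\end{thm}

The construction adapts the mechanism of Kumar \cite{Ku} and Bru\`e, Colombo and Kumar \cite{BCK}. It is simpler than theirs because the field need not be solenoidal. The additions are the discontinuity of the vacuum and the pair $(d,1)$.

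\subsection{Application to the Navier--Stokes and Euler equations}

Consider the barotropic compressible Navier--Stokes equations
\begin{equation}\label{NS}
\partial_t\vr+\Div(\vr\vu)=0,\qquad\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla\vr^\gamma=\Div\mathbb S(\nabla\vu)
\end{equation}
with constant viscosities and the no-slip condition in a bounded Lipschitz domain. All we use about a weak solution is that
$$
0\le\vr\in C_{\rm weak}(\overline I;L^\gamma(\Omega)),\qquad\vu\in L^2(I;W^{1,2}_0(\Omega;\R^d)),
$$
and that $\vr$ is a weak solution of (\ref{co}).

\begin{cor}\label{C1}
Let $d=3$ and $\gamma\ge4/3$, or $d=2$ and $\gamma>1$. For every weak solution of (\ref{NS}), the density is a renormalized time integrated weak solution of the continuity equation. It belongs to $C(\overline I;L^r(\Omega))$ for $1\le r<\gamma$, and the measure of its vacuum set is continuous in time.
\end{cor}

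\begin{cor}\label{C2}
Let $\vu\in L^2(I;W^{1,3/2}(\mathbb T^2;\R^2))$ be a distributional solution of the incompressible Euler equations on the two-dimensional torus. Then $\omega={\rm curl}\,\vu$ is a renormalized solution of $\partial_t\omega+\vu\cdot\nabla\omega=0$. In particular, outside a null set of times, the distribution function of $\omega(t,\cdot)$ does not depend on $t$.
\end{cor}

\begin{rmk}
\begin{enumerate}
\item For (\ref{NS}), the theory of \cite{DL} requires $\vr\in L^2(Q)$. In three dimensions the estimates of Lions \cite{Li} provide this for $\gamma\ge9/5$. For smaller $\gamma$, including the physical values $5/3$ and $7/5$, renormalization has been made a part of the definition of a solution, see \cite{FNP}, \cite{NP}. Corollary \ref{C1} shows that this requirement is redundant. The corollary does not use the momentum equation, and it does not decide whether a vacuum actually forms.
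\item The conclusion of Corollary \ref{C2} was known for vorticities in $L^\infty(I;L^2)$, see \cite{LMN}, and for lower exponents in special classes such as vanishing viscosity limits, see \cite{CS}. The exponent $3/2$ is also the one from which conservation of energy is known for all weak solutions, cf. \cite{CLNS}. It corresponds to equality in (\ref{A}).
\end{enumerate}
\end{rmk}

\section{Basic preliminaries}\label{S4}

We write $[g]_\ell$ for the convolution of $g$ in the space variables with a standard mollifier supported in $B_\ell$, and we set
$$
\osc g\,(t,x)=\frac1{|B_{4\ell}|}\int_{B_{4\ell}(x)}\big|g(t,y)-[g]_\ell(t,x)\big|\dy .
$$
By the continuity of translations,
\begin{equation}\label{osc}
\osc g\to0\ \mbox{ in }L^1(I\times\R^d)\mbox{ as }\ell\to0,\qquad\mbox{for every }g\in L^1(I\times\R^d).
\end{equation}
We recall the commutator lemma, see \cite[Lemma II.1]{DL}.

\begin{lem}\label{Lfr}
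If $\vu\in L^p(I;W^{1,q}_{\rm loc}(\Omega;\R^d))$ and $R\in L^{p'}(I;L^{q'}_{\rm loc}(\Omega))$, then $\Div([R]_\ell\vu)-\Div[R\vu]_\ell\to0$ in $L^1(I;L^1_{\rm loc}(\Omega))$ as $\ell\to0$.
\end{lem}

We shall need test functions of limited smoothness.

\begin{lem}\label{Ltest}
Let $\vr\in L^{p'}(I;L^1(\R^d))$ solve (\ref{cof}) in $I\times\R^d$, with $|\vr\vu|,f\in L^1(I\times\R^d)$. Let $[t_1,t_2]\subset\overline I$, and let $\Phi\in C_c([t_1,t_2]\times\R^d)$ be such that $\nabla\Phi$ is bounded and $\|\partial_t\Phi\|_{L^\infty(\R^d)}\in L^p(t_1,t_2)$. Then there is an absolutely continuous function on $[t_1,t_2]$ with derivative
$$
\int_{\R^d}\big(\vr(\partial_t\Phi+\vu\cdot\nabla\Phi)+f\Phi\big)\dx
$$
which equals $\int_{\R^d}\vr\Phi\dx$ at each $t\in[t_1,t_2]$ that is a Lebesgue point of $\vr:I\to L^1(\R^d)$.
\end{lem}

\begin{proof}
Mollifying $\Phi$, first in space and then in time, we obtain the formula for the derivative in ${\cal D}'(t_1,t_2)$. Since $\Phi$ is uniformly continuous, the one-sided time averages of $\int\vr\Phi\dx$ at a Lebesgue point of $\vr$ converge to its value at that point.
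\end{proof}

Finally, let $\sigma_d$ be the area of the unit sphere and define, for $h>0$,
$$
\vK(x)=\frac{x}{\sigma_d|x|^d},\qquad k_h(x)=\max\{|x|,h\}^{-d},\qquad\vK_h(x)=\frac{x\,k_h(x)}{\sigma_d},\qquad\Gamma_h(x)=\frac{1_{B_h}(x)}{\sigma_d|x|^{d-1}} .
$$
Note that $\int\Gamma_h\dx=h$. Since $\Div\vK$ is the Dirac mass, every compactly supported $\vU\in W^{1,1}(\R^d;\R^d)$ satisfies
\begin{equation}\label{rep}
\vU(y)=\int_{\R^d}\nabla\vU(z)\,\vK(y-z)\dz\quad\mbox{for a.a. }y .
\end{equation}

\begin{lem}\label{Lker}
We have $|\vK_h|\le Ch^{1-d}$, $|\vK-\vK_h|\le\Gamma_h$ and
$$
|\vK_h(x)-\vK_h(y)|\le C\big(k_h(x)+k_h(y)\big)|x-y|,
$$
with $C$ depending only on $d$.
\end{lem}

\begin{proof}
The first two bounds are evident. For the third, let $|x|\le|y|$ and write $xk_h(x)-yk_h(y)=(x-y)k_h(y)+x(k_h(x)-k_h(y))$. By the mean value theorem, the last term is at most $d\,k_h(x)|x-y|$ in modulus.
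\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S5}

If $q=1$, then $\beta=\infty$ and the theorem is the classical consequence of Lemma \ref{Lfr}, see \cite{DL}. Let $q>1$. As the spaces in (\ref{class}) are local, we may lower $q$ and $\beta$. By Remark \ref{R1} it suffices to consider the two cases
\begin{equation}\label{cases}
{\rm(i)}\quad1<q<d,\quad\beta'=\frac{(d-1)q}{d-q};\qquad\qquad{\rm(ii)}\quad d<q<\infty,\quad\beta'=\infty .
\end{equation}
We set
$$
\kappa=\frac{q-1}{d-1},\qquad\nu=1-\frac dq+\frac d{\beta'} .
$$
In both cases $\beta'\ge q$ and $\nu>0$. In case (i) we have $\kappa<1$ and $(1-\kappa)\beta'=q$. In case (ii) we have $\kappa>1$.

The proof rests on two lemmas. The first constructs the approximate velocity, and the second the kernel which it transports.

\subsection{Approximation of the velocity}

We regularize the kernel in (\ref{rep}) at a radius which is small where the gradient is large. The parameter $\ep$ below serves only to make the approximation Lipschitz, and will be sent to zero first.

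\begin{lem}\label{Lapp}
Assume (\ref{cases}). Let $\vU\in W^{1,q}(\R^d;\R^d)$ be supported in $B_4$, let $\|\nabla\vU\|_{L^q}\le N$ with $N>0$, and let $\delta,\ep\in(0,1]$. Set
\begin{equation}\label{hV}
h(z)=\max\Big\{\ep,\ \delta\Big(1+\frac{|\nabla\vU(z)|}N\Big)^{-\kappa}\Big\},\qquad\vV(y)=\int_{\R^d}\nabla\vU(z)\,\vK_{h(z)}(y-z)\dz .
\end{equation}
Then, with $C=C(d,q)$,
\begin{align}
\int_{\R^d}|\nabla\vU|\,h^{1-d}\dz&\le C\delta^{1-d}N,\label{app1}\\
\|\vU-\vV\|_{L^{\beta'}(\R^d)}&\le C(\delta+\ep^\nu)N.\label{app2}
\end{align}
\end{lem}

\begin{proof}
By homogeneity we may take $N=1$. Since $\kappa(d-1)=q-1$, the integral in (\ref{app1}) is at most $\delta^{1-d}\int_{B_4}(1+|\nabla\vU|)^q\dz$. This proves (\ref{app1}).

For $k=0,1,\dots$ let
$$
E_k=\{z\in B_4\,|\,2^k\le1+|\nabla\vU(z)|<2^{k+1}\},\qquad h_k=\delta2^{-k\kappa},\qquad a_k=h_k^{-1}\,\Gamma_{h_k}*1_{E_k}.
$$
Then $0\le a_k\le1$, $\int a_k\dy=|E_k|$ and $\sum_k2^{kq}|E_k|\le C$. On $E_k$ we have $h\le\max\{\ep,h_k\}$. Hence (\ref{rep}) and Lemma \ref{Lker} give
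$$
|\vU-\vV|\le\Gamma_\ep*|\nabla\vU|+2\delta\,W,\qquad W=\sum_{k\ge0}\lambda^ka_k,\qquad\lambda=2^{1-\kappa}.
$$
By Young's inequality with $\frac1m=1+\frac1{\beta'}-\frac1q$, the first term has $L^{\beta'}$ norm at most $\|\Gamma_\ep\|_{L^m}=C\ep^\nu$. It remains to bound $W$ in $L^{\beta'}$.

In case (ii), $\lambda<1$ and so $W\le C$. In case (i), $\lambda>1$. Put $Z=(\sum_k\lambda^{k\beta'}a_k)^{1/\beta'}$. At a given point, the terms of $W$ with $\lambda^k\le Z$ add up to at most $CZ$, because $a_k\le1$. The other terms satisfy $\lambda^ka_k\le Z^{1-\beta'}\lambda^{k\beta'}a_k$ and add up to at most $Z$. Thus $W\le CZ$. Since $\lambda^{\beta'}=2^q$,
$$
\int_{\R^d}W^{\beta'}\dy\le C\sum_k2^{kq}|E_k|\le C .\qedhere
$$
\end{proof}

\subsection{A transported cut-off function}

The point of the following lemma is that the bound on $\nabla\phi$ does not involve the Lipschitz constant of $\vV$.

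\begin{lem}\label{Lcut}
There are constants $c_0,C_0>0$, depending only on $d$, with the following property. Let $J=[t_1,t_2]$, let $F\in L^1(J\times\R^d;\R^{d\times d})$, and let $h$ be a measurable function on $J\times\R^d$ with $\inf h>0$. Suppose that
\begin{equation}\label{small}
\int_J\int_{\R^d}|F|\,h^{1-d}\dz\dt\le c_0,
\end{equation}
and set $\vV(t,y)=\int_{\R^d}F(t,z)\vK_{h(t,z)}(y-z)\dz$. Then there is a continuous function $\phi:J\times\R^d\to[0,1]$ of class $W^{1,1}$ such that
\begin{equation}\label{phi}
\begin{gathered}
\partial_t\phi+\vV\cdot\nabla\phi=0,\qquad|\nabla\phi|\le C_0\qquad\mbox{a.e. in }J\times\R^d,\\
\phi(t,\cdot)=1\mbox{ in }B_{1/2},\qquad\phi(t,\cdot)=0\mbox{ outside }B_{5/2}\qquad\mbox{for all }t\in J.
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
All constants in this proof depend only on $d$. Let
$$
\mu(t)=\int_{\R^d}|F|\,h^{1-d}\dz,\qquad g(t,y)=\int_{\R^d}|F(t,z)|\,k_{h(t,z)}(y-z)\dz .
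$$
The function $g$ is continuous in $y$ and bounded by $(\inf h)^{-d}\|F(t)\|_{L^1}$. By Lemma \ref{Lker},
\begin{equation}\label{two}
|\vV(t,y)|\le C\mu(t),\qquad|\vV(t,y)-\vV(t,y')|\le C\big(g(t,y)+g(t,y')\big)|y-y'| .
\end{equation}
Thus $\vV\in L^1(J;W^{1,\infty})$. Its flow $Y(t,\cdot)$, with $Y(t_1,a)=a$, consists of bi-Lipschitz homeomorphisms of $\R^d$. If $c_0$ is small, then
\begin{equation}\label{disp}
|Y(t,a)-a|\le1/2\quad\mbox{for all }t\in J,\ a\in\R^d .
\end{equation}

\emph{Step 1: good spheres stay apart.} For $r\in[1,2]$ define
$$
S_r(t)=Y(t,\partial B_r),\qquad m(t,r)=\max_{S_r(t)}g(t,\cdot),\qquad A_t=\Big\{r\in[1,2]\ \Big|\ \int_{t_1}^tm(s,r)\,{\rm d}s\le1\Big\}.
$$
The function $m$ is measurable in $t$ and continuous in $r$. The sets $A_t$ are compact and decrease with $t$. If $|a|,|a'|\in A_t$, then (\ref{two}) and Gronwall's lemma give $|Y(t,a)-Y(t,a')|\ge c|a-a'|$. Consequently,
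\begin{equation}\label{sep}
\dist\big(S_r(t),S_{r'}(t)\big)\ge c\,|r-r'|\qquad\mbox{for all }r,r'\in A_t .
\end{equation}

\emph{Step 2: most spheres are good.} Fix $t$ and $z$, and write $h=h(t,z)$, $D(r)=\dist(z,S_r(t))$. By (\ref{sep}), the set $\{r\in A_t\,|\,D(r)\le s\}$ has diameter, and hence measure, at most $Cs$. Since $d\ge2$,
$$
\int_{A_t}\max\{D(r),h\}^{-d}\dr=d\int_h^\infty s^{-d-1}\big|\{r\in A_t\,|\,D(r)\le s\}\big|\,{\rm d}s\le Ch^{1-d}.
$$
The integrand on the left is the maximum of $k_h(\cdot-z)$ over $S_r(t)$. Multiplying by $|F(t,z)|$ and integrating in $z$, we get
$$
\int_{A_t}m(t,r)\dr\le C\mu(t).
$$
Let $A=A_{t_2}$. If $r\in[1,2]\setminus A$, then $\int_Jm(t,r)1_{A_t}(r)\dt=1$ by the definition of $A_t$. Therefore
$$
1-|A|\le\int_J\int_{A_t}m(t,r)\dr\dt\le Cc_0 .
$$
We fix $c_0$ so small that $|A|\ge1/2$.

\emph{Step 3: the cut-off function.} Define
$$
\phi\big(t,Y(t,a)\big)=\frac{\big|A\cap(|a|,\infty)\big|}{|A|}.
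$$
This is the solution of the transport equation with the field $\vV\in L^1(J;W^{1,\infty})$ and a Lipschitz initial datum, so it is of class $W^{1,1}$ and satisfies the equation a.e. The second line of (\ref{phi}) follows from (\ref{disp}).

To estimate the gradient, take $y=Y(t,a)$ and $y'=Y(t,a')$ with $|a|\le|a'|$ and $\phi(t,y)\ne\phi(t,y')$. Let $r$ and $r'$ be the least and the greatest element of $A\cap[|a|,|a'|]$. Then $|\phi(t,y)-\phi(t,y')|\le2(r'-r)$. On the segment $[y,y']$ the continuous function $|Y(t,\cdot)^{-1}|$ takes all values between $|a|$ and $|a'|$. Hence the segment meets both $S_r(t)$ and $S_{r'}(t)$. As $A\subset A_t$, inequality (\ref{sep}) yields $|y-y'|\ge c(r'-r)$. So $\phi(t,\cdot)$ is Lipschitz with constant $C_0=2/c$.
\end{proof}

\subsection{The renormalized equation}

Fix $\varphi\in C_c^\infty(Q)$ and $b$ in (\ref{ren}). By approximation we may suppose $b\in C^2(\R)$. The functions $b(z)$, $b'(z)$ and $zb'(z)$ are then bounded and Lipschitz.

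Take $\chi\in C^\infty_c(\Omega)$ equal to one near the spatial support of $\varphi$, and $\widetilde\chi\in C^\infty_c(\Omega)$ equal to one near the support of $\chi$. We replace $\vr$, $\vu$, $f$ by $\chi\vr$, $\widetilde\chi\vu$, $\chi f+\vr\vu\cdot\nabla\chi$. This changes nothing near the support of $\varphi$. We may therefore assume that (\ref{cof}) holds in $I\times\R^d$, that all functions have compact support in space, and that
$$
\vr\in L^{p'}(I;L^\beta(\R^d)),\qquad\vu\in L^p(I;W^{1,q}(\R^d;\R^d)),\qquad f\in L^1(I\times\R^d).
$$

We use three parameters $\ep,\ell,\eta\in(0,1]$. The constants, including those in $O(\cdot)$, depend only on $d$, $q$, $b$, $\varphi$ and the mollifier. Define the following functions of $(t,x)$:
\begin{gather*}
P_\ell=1+\Big(\frac1{|B_{4\ell}|}\int_{B_{4\ell}(x)}|\vr|^\beta\dy\Big)^{1/\beta},\qquad G_\ell=1+\Big(\frac1{|B_{4\ell}|}\int_{B_{4\ell}(x)}|\nabla\vu|^q\dy\Big)^{1/q},\\
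H_\ell=P_\ell^{(d-1)/d}\,G_\ell,\qquad\Theta_\ell=\min\{1,\osc\vr\}.
\end{gather*}
They are continuous in $x$. For fixed $\ell$, the product $P_\ell G_\ell$ belongs to $L^1(I;L^\infty(\R^d))$.

Let $B$ be a ball. For a.a. $t$, we have $P_\ell\to1+|\vr|$ in $L^\beta(B)$ and $G_\ell\to1+|\nabla\vu|$ in $L^q(B)$ as $\ell\to0$. By (\ref{A}) and H\"older's inequality, $H_\ell(t,\cdot)$ converges in $L^1(B)$, and its norm is bounded by a fixed multiple of $(1+\|\vr(t)\|_{L^\beta})(1+\|\nabla\vu(t)\|_{L^q})\in L^1(I)$. Therefore
\begin{equation}\label{Hconv}
H_\ell\to H:=(1+|\vr|)^{(d-1)/d}(1+|\nabla\vu|)\quad\mbox{in }L^1(I\times B).
\end{equation}

Let $X(t,a)$ be the flow of $[\vu]_\ell$ with $X(0,a)=a$, and let ${\cal J}=\det\nabla_aX>0$. In Steps 1--3 we fix $a$ and write $X(t)=X(t,a)$. The functions $P_\ell$, $G_\ell$, $H_\ell$, $\Theta_\ell$, $[g]_\ell$ and $\osc g$ are there evaluated at $(t,X(t))$.

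\medskip
\emph{Step 1: kernels along a trajectory.} Fix $\zeta\in C^\infty_c(B_4)$ with $\zeta=1$ in $B_3$, and set
$$
\vU(t,y)=\zeta(y)\,\frac{\vu(t,X(t)+\ell y)-[\vu]_\ell(t,X(t))}{\ell}.
$$
By Poincar\'e's inequality, $\|\nabla\vU(t)\|_{L^q}\le C_1G_\ell$. For a.a. $t$ we define $h(t,\cdot)$ and $\vV(t,\cdot)$ by (\ref{hV}) with
$$
N=C_1G_\ell,\qquad\delta=\eta\,P_\ell^{-1/d}.
$$
With this choice Lemma \ref{Lapp} gives
\begin{equation}\label{bal}
\int_{\R^d}|\nabla\vU|h^{1-d}\dz\le C_2\eta^{1-d}H_\ell,\qquad P_\ell\|\vU-\vV\|_{L^{\beta'}}\le Ce,
\end{equation}
where
$$
e=\eta H_\ell+\ep^\nu P_\ell G_\ell .
$$
Introduce the absolutely continuous, strictly increasing function
$$
\tau(t)=\frac{C_2}{c_0}\,\eta^{1-d}\int_0^tH_\ell(s,X(s))\,{\rm d}s .
$$
For $\theta\in(0,1)$, let $t_1<\dots<t_n$ be the points of $I$, if any, at which $\tau-\theta$ is an integer. Since $\tau$ maps null sets to null sets, for a.a. $\theta$ all of them are Lebesgue points of $\vr:I\to L^1(\R^d)$. We consider only such $\theta$.

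The points $t_j$ divide $\overline I$ into intervals on each of which (\ref{small}) holds with $F=\nabla\vU$. On each of these intervals we take $\phi$ from Lemma \ref{Lcut} and put
$$
\Phi(t,x)=\ell^{-d}\phi\Big(t,\frac{x-X(t)}\ell\Big),\qquad M(t)=\int_{\R^d}\Phi\dx,\qquad\langle g\rangle(t)=\frac1{M(t)}\int_{\R^d}g\,\Phi\dx .
$$
By (\ref{phi}), $M\ge|B_{1/2}|$, and so
\begin{equation}\label{mean}
\big|\langle g\rangle-[g]_\ell\big|\le C\osc g,\qquad|\langle\vr\rangle|\le CP_\ell .
\end{equation}

\medskip
\emph{Step 2: the equation for the mean value.} As $X'=[\vu]_\ell$ and $\zeta=1$ on the support of $\phi$,
$$
(\partial_t\Phi+\vu\cdot\nabla\Phi)(t,X(t)+\ell y)=\ell^{-d}\big((\vU-\vV)\cdot\nabla\phi\big)(t,y).
$$
For fixed $\ell$ and $\ep$, the norm $\|\partial_t\Phi(t)\|_{L^\infty}$ is bounded by a multiple of $\|\vu(t)\|_{W^{1,q}}$. Thus Lemma \ref{Ltest} applies. Using $|\nabla\phi|\le C_0$, H\"older's inequality in the variable $y$, and (\ref{bal}), we find
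$$
\frac{\rm d}{{\rm d}t}\big(M\langle\vr\rangle\big)=M\langle f\rangle+O(e),\qquad\frac{{\rm d}M}{{\rm d}t}=M\langle\Div\vu\rangle+O(e/P_\ell).
$$
Hence $\langle\vr\rangle$ has an absolutely continuous representative on each interval of the partition, and by the second bound in (\ref{mean})
$$
\frac{\rm d}{{\rm d}t}\langle\vr\rangle=\langle f\rangle-\langle\vr\rangle\langle\Div\vu\rangle+O(e).
$$
We multiply by $b'(\langle\vr\rangle)$ and use the first bound in (\ref{mean}). Since $b$, $b'$ and $zb'$ are bounded and Lipschitz, we obtain
\begin{align}
\frac{\rm d}{{\rm d}t}b(\langle\vr\rangle)&=Z_\ell+O(e+r_\ell),\label{ode}\\
b(\langle\vr\rangle)&=b([\vr]_\ell)+O(\Theta_\ell),\label{close}
\end{align}
where
\begin{align*}
Z_\ell&=b'([\vr]_\ell)\big([f]_\ell-[\vr]_\ell[\Div\vu]_\ell\big),\\
r_\ell&=\osc f+\osc\Div\vu+\Theta_\ell\big(|[f]_\ell|+|[\Div\vu]_\ell|\big).
\end{align*}
By Lemma \ref{Ltest} and the choice of $\theta$, relation (\ref{close}) holds at $t_j$ for both one-sided limits of $\langle\vr\rangle$. The jump of $b(\langle\vr\rangle)$ at $t_j$ is therefore $O(\Theta_\ell(t_j,X(t_j)))$.

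\medskip
\emph{Step 3: averaging over the partitions.} The function $\psi(t)=\varphi(t,X(t)){\cal J}(t,a)$ is absolutely continuous and has compact support in $I$. Multiply (\ref{ode}) by $\psi$, integrate by parts on each interval, and use (\ref{close}). This gives
$$
\Big|\int_I\big(b([\vr]_\ell)\psi'+Z_\ell\psi\big)\dt\Big|\le C\int_I\big((e+r_\ell)|\psi|+\Theta_\ell|\psi'|\big)\dt+C\sum_j(\Theta_\ell|\psi|)(t_j).
$$
The kernels no longer appear, and only the last sum depends on $\theta$. By the change of variable $t\mapsto\tau(t)$,
$$
\int_0^1\sum_j(\Theta_\ell|\psi|)(t_j)\,{\rm d}\theta=\int_I\Theta_\ell|\psi|\,\tau'\dt .
$$
Thus, for every $a\in\R^d$,
\begin{equation}\label{traj}
\Big|\int_I\big(b([\vr]_\ell)\psi'+Z_\ell\psi\big)\dt\Big|\le C\int_I\Big(\big(e+r_\ell+\eta^{1-d}\Theta_\ell H_\ell\big)|\psi|+\Theta_\ell|\psi'|\Big)\dt .
\end{equation}
We now let $\ep\to0$, which replaces $e$ by $\eta H_\ell$ in (\ref{traj}).

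\medskip
\emph{Step 4: the limit passage.} By Liouville's formula,
$$
\psi'=\big(\partial_t\varphi+[\vu]_\ell\cdot\nabla\varphi+\varphi\,[\Div\vu]_\ell\big)(t,X(t,a))\,{\cal J}(t,a).
$$
We integrate (\ref{traj}) with respect to $a$ and substitute $x=X(t,a)$. The factor ${\cal J}$ is absorbed exactly, so no bound on the compression of the flow is needed. We get
\begin{multline*}
\Big|\int_Q\Big(b([\vr]_\ell)\big(\partial_t\varphi+[\vu]_\ell\cdot\nabla\varphi+\varphi\,[\Div\vu]_\ell\big)+Z_\ell\varphi\Big)\dx\dt\Big|\\
\le C\int_{{\rm supp}\,\varphi}\Big(\eta H_\ell+r_\ell+\Theta_\ell\big(1+|[\vu]_\ell|+|[\Div\vu]_\ell|+\eta^{1-d}H_\ell\big)\Big)\dx\dt .
\end{multline*}
Let $\ell\to0$ with $\eta$ fixed. By (\ref{osc}), $\Theta_\ell\to0$ in measure, and $0\le\Theta_\ell\le1$. All factors multiplying $\Theta_\ell$, including those in $r_\ell$, converge in $L^1({\rm supp}\,\varphi)$, see (\ref{Hconv}). Hence these products tend to zero in $L^1$. The other terms of $r_\ell$ tend to zero by (\ref{osc}). On the left, $b([\vr]_\ell)$, $b'([\vr]_\ell)$ and $[\vr]_\ell b'([\vr]_\ell)$ are bounded and converge in measure. We arrive at
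\begin{multline*}
\Big|\int_Q\Big(b(\vr)\big(\partial_t\varphi+\vu\cdot\nabla\varphi+\varphi\,\Div\vu\big)+b'(\vr)(f-\vr\,\Div\vu)\varphi\Big)\dx\dt\Big|\\
\le C\eta\int_{{\rm supp}\,\varphi}H\dx\dt .
\end{multline*}
Letting $\eta\to0$ we obtain (\ref{rco}). Theorem \ref{T1} is proved.

\section{Proof of Theorems \ref{T2}--\ref{T3} and Corollaries \ref{C1}--\ref{C2}}\label{S6}

\subsection{Proof of Theorem \ref{T2}}

By Theorem \ref{T1}, equation (\ref{rco}) holds with $f=0$. Since $b$ is bounded, there is a unique ${\cal B}\in C_{\rm weak}(\overline I;L^2(\Omega))$ equal to $b(\vr)$ for a.a. $t$, and (\ref{rint}) holds with ${\cal B}$ on its left hand side.

We claim that ${\cal B}(t_0)=b(\vr(t_0))$ for every $t_0$. If $t_0<T$, replace $(\vr,\vu)$ by $(\vr(t_0),0)$ for $t<t_0$. By weak continuity the new pair is a distributional solution on $(t_0-1,T)$, so it is renormalized. The corresponding weakly continuous function equals $b(\vr(t_0))$ for $t<t_0$ and ${\cal B}(t)$ for $t>t_0$. This proves the claim for $t_0<T$. For $t_0=T$ we argue in the same way, extending the solution by $(\vr(T),0)$ for $t>T$. Thus (\ref{rint}) holds.

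Both $b(\vr)$ and $b^2(\vr)$ are weakly continuous, hence $b(\vr)\in C(\overline I;L^2(\Omega))$. The set $\{\vr(t)\,|\,t\in\overline I\}$ is weakly compact in $L^1(\Omega)$ and so equi-integrable. Therefore smooth truncations of $\vr(t)$ converge to $\vr(t)$ in $L^1(\Omega)$ uniformly in $t$. This proves Statement 1.

For Statement 2 we proceed as in \cite{NP}. Take $b\in C_c^1(\R)$ with $b(0)=1$ and put $b_n(z)=b(nz)$. Then $b_n(z)\to1_{\{z=0\}}$ and $zb_n'(z)\to0$, pointwise and boundedly. Identity (\ref{rint}) gives, for all $t_1,t_2\in\overline I$,
$$
\Big[\int_\Omega s_\vr\varphi\dx\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int_\Omega s_\vr\big(\partial_t\varphi+\vu\cdot\nabla\varphi+\varphi\,\Div\vu\big)\dx\dt .
$$
So $s_\vr$ solves the pure transport equation and is weakly continuous in $L^2(\Omega)$. As $s_\vr^2=s_\vr$, it is strongly continuous. The theorem is proved.

\subsection{Proof of Theorem \ref{T3}}

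Extend $\vr=\vr_1-\vr_2$ and $\vu$ by zero to $t<0$. By Theorem \ref{T1}, $\vr$ is renormalized in $(-1,T)\times\Omega$. Using the functions $1-b_n$, with $b_n$ as above, we see that $s=1_{\{\vr\ne0\}}$ satisfies
\begin{equation}\label{s}
\partial_ts+\Div(s\vu)=s\,\Div\vu\quad\mbox{in }{\cal D}'((-1,T)\times\Omega),\qquad s=0\mbox{ for }t<0 .
\end{equation}
In a bounded Lipschitz domain let $\xi_n=\min\{1,(n\,\dist(x,\partial\Omega)-1)^+\}$. The Poincar\'e inequality in a boundary strip gives
\begin{equation}\label{strip}
\|\vu\cdot\nabla\xi_n\|_{L^q(\Omega)}\le C\|\nabla\vu\|_{L^q(\Omega_n)},\qquad\Omega_n=\{x\in\Omega\,|\,\dist(x,\partial\Omega)<C/n\},
\end{equation}
and $\nabla\xi_n$ is supported in $\Omega_n$. In particular, $\vu\cdot\nabla\xi_n\to0$ in $L^1(Q)$.

\emph{Statement 1.} Testing (\ref{s}) by $\xi_n$, we get for a.a. $t$
$$
\int_\Omega(s\xi_n)(t)\dx\le\int_0^t\|(\Div\vu)^+\|_{L^\infty}\int_\Omega s\xi_n\dx\,{\rm d}t'+\int_Q(\partial_t\xi_n+\vu\cdot\nabla\xi_n)^+\dx\dt .
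$$
The last term tends to zero and $\xi_n\to1$. Gronwall's lemma yields $s=0$.

On the torus we take $\xi_n=1$. On $\R^d$ we write $|\vu|\le(1+|x|)(g(t,x)+m(t))$ with nonnegative integrable $g$ and $m$, and we take
$$
\xi_n=\xi\Big(\log(1+|x|)+\int_0^tm\,{\rm d}t'-n\Big).
$$
Here $\xi$ is smooth and nonincreasing, $\xi=1$ on $(-\infty,0]$ and $\xi=0$ on $[1,\infty)$. Then $\partial_t\xi_n+\vu\cdot\nabla\xi_n\le Cg\,1_{\{\log(1+|x|)\ge n-\|m\|_{L^1}\}}$, and the same argument applies.

\emph{Statement 2.} By Lemma \ref{Lfr}, $\partial_t[R]_\ell+\Div([R]_\ell\vu)\to0$ in $L^1(I;L^1_{\rm loc}(\Omega))$. The function $[R]_\ell\xi_n$ is absolutely continuous on $\overline I$ and Lipschitz in space. We use it as a test function in (\ref{s}) and let $\ell\to0$. For a.a. $t$ this gives
$$
\int_\Omega(sR)(t)\,\xi_n\dx=\int_0^t\!\!\int_\Omega sR\,\vu\cdot\nabla\xi_n\dx\,{\rm d}t'\le C\int_I\|R\|_{L^{q'}(\Omega_n)}\|\nabla\vu\|_{L^q(\Omega_n)}\dt .
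$$
The right hand side tends to zero as $n\to\infty$, because at least one of $q$, $q'$ is finite. Hence $sR=0$ a.e. The theorem is proved.

\subsection{Proof of Corollaries \ref{C1}--\ref{C2}}

In Corollary \ref{C1}, the pair $(q,\beta)=(2,\gamma)$ satisfies (\ref{A}), so Theorem \ref{T2} applies. To admit $\varphi\in C^\infty(\overline Q)$ in (\ref{rint}), we test by $\varphi\xi_n$ and use (\ref{strip}) together with the boundedness of $b$. Continuity in $L^r(\Omega)$ follows by interpolation.

In Corollary \ref{C2}, we have $W^{1,3/2}(\mathbb T^2)\subset L^6(\mathbb T^2)$. Hence the identity ${\rm curl}\,\Div(\vu\otimes\vu)=\Div(\omega\vu)$ extends by density from smooth solenoidal fields to solenoidal fields in $W^{1,3/2}$. Thus $\omega$ is a distributional solution of (\ref{co}). Theorem \ref{T1} applies with $d=2$, $q=\beta=3/2$ and $p=\alpha=2$. Integrating (\ref{rco}) over the torus, we see that $\int b(\omega)\dx$ is a.e. constant in time. A countable family of functions $b$ determines the distribution function, which finishes the proof.

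\section{Proof of Theorem \ref{T4}}\label{S7}

If (\ref{A}) fails, then either $q<d$, $\beta<\infty$ and $d(\beta-1)/q'<\frac dq-1$, or $(q,\beta)=(d,1)$. In the first case choose $a>0$ such that $ad(\beta-1)<1$ and $a(\frac dq-1)>\frac1{q'}$, and set
$$
\lambda_k=10^{-2}\,2^{-ak},\qquad w(\lambda)=\lambda^{d/q-1}.
$$
In the second case set
$$
\lambda_k=10^{-2}\exp(-4^k),\qquad w(\lambda)=|\log\lambda|^{-(d-1)/d}.
$$
In both cases, for some $\vartheta<1$,
\begin{equation}\label{sums}
\sum_k2^{-k}\lambda_{k+1}^{-d(\beta-1)}<\infty,\qquad2^{k/q'}w(\lambda_k)\le C\vartheta^k .
\end{equation}

We call $\int\|\nabla\vu\|_{L^q}\dt$ the \emph{cost} and $\iint\vr|\vu|\dx\dt$ the \emph{flux} of a solution. Reversal and reparametrization of time map solutions to solutions and preserve both quantities. For a cube $E$, we denote by $\lambda E$ the concentric cube with the side multiplied by $\lambda$. The density $\lambda^{-d}1_{\lambda E}$, whose mass is $|E|$, is called the \emph{$\lambda$-state} of $E$.

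\medskip
\emph{Step 1: splitting one cube.} Let $E=(-\frac12,\frac12)^d$ and $0<\lambda'\le\lambda\le10^{-2}$. We construct a solution, compactly supported in $E$, which leads from the $\lambda$-state of $E$ to the sum of the $\lambda'$-states of its $2^d$ dyadic children. Its cost is at most $Cw(\lambda)$, its flux is at most $C$, and its density is at most $(\lambda')^{-d}$.

The coordinate hyperplanes cut $\lambda E$ into cubes $D_{\bf e}$, indexed by ${\bf e}\in\{-1,1\}^d$. We first translate them, so that they occupy $D_{\bf e}+t{\bf e}$ at time $t\in(0,\frac{1-\lambda}4)$. Any velocity equal to ${\bf e}$ on $D_{\bf e}+t{\bf e}$ will do. Put $t_*=\lambda$ if $q<d$, and $t_*=\sqrt\lambda$ if $q=d$. Let $\zeta\in C_c^\infty((-2,2)^d)$ be equal to one on $[-1,1]^d$. For $t<t_*$ take
$$
u_i(t,x)=\zeta\Big(\frac x{\lambda+t}\Big)\max\Big\{-1,\min\Big\{1,\frac{x_i}t\Big\}\Big\}.
$$
Then $\|\nabla\vu\|_{L^q}\le Ct^{1/q-1}(\lambda+t)^{(d-1)/q}$, so this stage costs at most $Ct_*^{d/q}\le Cw(\lambda)$.

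For $t>t_*$ take $\vu=\sum_{\bf e}{\bf e}\,\zeta_{\bf e}(x-t{\bf e})$. Here $\zeta_{\bf e}$ equals one on $D_{\bf e}$, vanishes outside the $t_*$-neighbourhood of $D_{\bf e}$, and satisfies $\|\nabla\zeta_{\bf e}\|_{L^q}\le Cw(\lambda)$. A cut-off which is linear in the distance to $D_{\bf e}$ has these properties if $q<d$, and a logarithmic one if $q=d$. The summands live in different orthants.

At the end the small cubes are centered at the centers $x_{\bf e}$ of the children. We then shrink their side $r(t)$ from $\lambda/2$ to $\lambda'/2$, using the fields $\frac{r'}r(x-x_{\bf e})\zeta(\frac{x-x_{\bf e}}r)$. This costs at most $C\lambda^{d/q}\le Cw(\lambda)$. The total mass is one and each particle travels a bounded distance, so the flux is bounded.

\medskip
\emph{Step 2: spreading the mass over a slab.} For a dyadic interval $J\subset(0,1)$ of length $2^{-k}$, the slab $S_J=J\times(0,1)^{d-1}$ is a union of dyadic cubes of side $2^{-k}$. We say that $S_J$ is \emph{concentrated} if each of these cubes is in its $\lambda_k$-state. Let ${\cal O}_J$ be the operation which performs Step 1, rescaled in space and with $(\lambda,\lambda')=(\lambda_k,\lambda_{k+1})$, simultaneously in all these cubes. It turns a concentrated slab into two concentrated slabs of half the width. Its cost is at most $C2^{-k/q}w(\lambda_k)$ and its flux is at most $C4^{-k}$. We give it the duration $|J|^2$.

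Fix $J_0$ of length $2^{-n}$. Order the dyadic intervals contained in $J_0$ by declaring that $J$ precedes $J'$ if $J'$ is strictly contained in $J$ or lies to the right of $J$. We start from the concentrated slab $S_{J_0}$, and begin ${\cal O}_J$ at the time equal to the sum of the durations of all preceding operations. The time intervals so obtained are disjoint and fill a bounded interval up to a null set.

While ${\cal O}_J$ runs, we let the velocity vanish outside $S_J$, and we define the density in $S_{J_0}\setminus S_J$ as follows. To the left of $S_J$ it equals one. The part to the right of $S_J$ is a union of maximal dyadic slabs, at most one of each width, and all of them are concentrated.

This pair solves (\ref{co}) and leads from the concentrated slab to $1_{S_{J_0}}$. Indeed, omit all operations with $|J|\le2^{-m}$. What remains is a finite concatenation of solutions, in which the finished part consists of concentrated slabs of width $2^{-m}$. As $m\to\infty$, its densities converge to $\vr(t)$ weakly as measures, for a.a. $t$ and at the final time, and its momenta converge to $\vr\vu$ in $L^1$.

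Denote this process by ${\cal P}_{J_0}$. By (\ref{sums}), its cost is at most
$$
C\sum_{k\ge n}2^{k-n}2^{-k/q}w(\lambda_k)\le C2^{-n}\vartheta^n .
$$
Its flux and duration are at most $C4^{-n}$. A slab of width $2^{-k}$ which is concentrated or is being processed has mass $2^{-k}$ and density at most $\lambda_{k+1}^{-d}$. Hence, for a.a. $t$ and all $k$,
\begin{equation}\label{unif}
\int\vr^\beta\dx\le C,\qquad\int_{\{\vr>\lambda_k^{-d}\}}\vr\dx\le C2^{-k}.
\end{equation}

\medskip
\emph{Step 3: creation of vacuum.} The process ${\cal P}_{J_0}$ acts separately in each dyadic cube $E\subset S_{J_0}$ of side $2^{-n}$. Contract it by the factor $\frac12$ about the center of each $E$ and multiply the density by $2^d$. We obtain a process ${\cal P}'_{J_0}$ which leads from the $\frac{\lambda_n}2$-states of these cubes to their $\frac12$-states and obeys the same bounds, up to constants.

Start from $\vr=1$ in $\Omega$. In the slab $S_{J_0}$, run ${\cal P}_{J_0}$ backwards, shrink the $\lambda_n$-states to $\frac{\lambda_n}2$-states in time $4^{-n}$ as in Step 1, and run ${\cal P}'_{J_0}$. Do this for the $2^n$ slabs one after another. The density then takes only the values $0$ and $2^d$, and it vanishes on a set of measure $1-2^{-d}$. Keep it at rest for the time $2^{-n}$, and return to $\vr=1$ by reversing the whole motion. This is the $n$-th \emph{round}. Its cost is at most $C\vartheta^n$, and its flux and duration are at most $C2^{-n}$.

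Place the rounds on consecutive time intervals accumulating from the right at a time $t_0$, and put $(\vr,\vu)=(1,0)$ for $t\le t_0$. Each round begins and ends with $\vr=1$, and the costs, fluxes and durations are summable. We thus get a distributional solution with $\vu\in L^1_tW^{1,q}_0$ and $\vr\vu\in L^1$. By (\ref{unif}), the functions $\vr(t)$ are bounded in $L^\beta(\Omega)$ and equi-integrable, outside a null set of times. Together with the equation, this gives a weakly continuous representative with values in $L^\beta(\Omega)$. In the new time $t+\int_{t_0}^t\|\nabla\vu\|_{L^q}\,{\rm d}t'$ the velocity is bounded in $W^{1,q}_0$. After an affine change of time, the rounds fill $(T/2,T)$.

Finally, take $b$ in (\ref{ren}) with $b(1)=1$ and $b(0)=b(2^d)=0$, and $\xi\in C_c^\infty(\Omega)$ with $\int_\Omega\xi\dx=1$. Then $\int_\Omega b(\vr)\xi\dx$ equals one for $t<T/2$ and vanishes on intervals accumulating at $T/2$. It has no continuous representative, so (\ref{rco}) cannot hold. Theorem \ref{T4} is proved.

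\end{document}
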